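\documentclass[11pt,a4paper]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[boxed]{algorithm2e}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\Ot}{\widetilde O}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\port}{\mathrm{port}}
\newcommand{\ind}{\hspace*{5mm}}

\title{Sparsifying Graphs with Short Walks:\\ An Optimal Quantum Speedup with $O(\log n)$ Qubits and No QRAM}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Apers and de Wolf (2020) showed that a quantum computer can find an $\varepsilon$-spectral sparsifier of a graph with $n$ nodes and $m$ edges in time $\Ot(\sqrt{mn}/\varepsilon)$. Besides the input oracle, their algorithm needs a memory of $\Ot(\sqrt{mn}/\varepsilon)$ bits which can be read in superposition (a QRAM). In this paper, we show that no such memory is necessary.

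Our main result is an algorithm with the same running time which uses $O(\log n)$ qubits, controlled by an ordinary classical computer. It applies to graphs with polynomially bounded integer weights, given by an adjacency matrix or by sorted adjacency lists. It builds on the approach of Kosowski (2013) to undirected connectivity: short walks are released from random landmark nodes, with a stationary distribution chosen so that they seldom return to their origin. We use quantum versions of such walks to list all edges of large effective resistance. The speedups for Laplacian systems and approximate minimum cut thereby become free of QRAM as well.

Finally, we verify that in our input model the running time is optimal up to poly-logarithmic factors, even among algorithms with unlimited quantum memory.
\end{abstract}

\section{Introduction}

In the \emph{spectral sparsification problem}, we are given a weighted undirected graph $G$ with $n$ nodes and $m$ edges, and a parameter $0<\varepsilon<1$. The task is to find an \emph{$\varepsilon$-sparsifier} of $G$ with few edges, that is, a reweighted subgraph $H$ whose Laplacian satisfies
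$$(1-\varepsilon)L_G\preceq L_H\preceq(1+\varepsilon)L_G .$$
Such a subgraph approximates all cuts and all effective resistances of $G$, and can replace $G$ when solving Laplacian linear systems. A sparsifier with $O(n\log n/\varepsilon^2)$ edges can be computed classically in time $\Ot(m)$~\cite{SS}.

Apers and de Wolf~\cite{AdW} reduced the time to $\Ot(\sqrt{mn}/\varepsilon)$ on a quantum computer, and proved a matching lower bound. Their algorithm runs Grover searches for edges which are important relative to the part of the graph found so far. Every step of such a search looks up, in superposition, what is known about the endpoints of an edge. For these tables and for its random choices, the algorithm uses a QRAM of $\Ot(\sqrt{mn}/\varepsilon)$ bits, and each access is charged $\Ot(1)$ time.

This is a strong assumption, whose plausibility is disputed (see~\cite{JR}). A circuit which looks up an arbitrary table needs a number of gates almost linear in the size of the table. Already for tables with one entry per node, this cost makes the quantum algorithm slower than the classical one. The difficulty is separate from that of accessing the input, since it persists when the edge weights are computed by a small circuit. To our knowledge, it has remained open whether the speedup, or any polynomial part of it, survives without QRAM.

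The main result of this paper is that all of it survives. We compute an $\varepsilon$-sparsifier with $O(n\log n/\varepsilon^2)$ edges in time $\Ot(\sqrt{mn}/\varepsilon)$, counting all gates, queries and classical operations, on a machine with $O(\log n)$ qubits. Its remaining memory is classical, has size $\Ot(n/\varepsilon^2)$, and is never addressed in superposition. For adjacency matrices, the time bound is $\Ot(n^{3/2}/\varepsilon)$. For adjacency lists, we need one assumption which is not made in~\cite{AdW}: it must be possible to locate a given neighbor in a list quickly, as is the case when the lists are sorted.

The idea comes from Kosowski's classical time-space trade-off for $s$-$t$ connectivity~\cite{K}. He uses a walk which gives every node a fair share of the stationary distribution. Such a walk returns to its origin only about $\sqrt t$ times in $t$ steps, provided the degrees are not too large. Consequently, when started from a random landmark, it crosses any fixed edge with probability about $\sqrt t/n$. It thus takes about $n/\sqrt t$ walks of length $t$ to discover an edge. We observe that if each of these walks costs $\sqrt t$ rather than $t$, as one may hope on a quantum computer, then \emph{the total cost is the same for every $t$}. We can therefore afford to try all lengths, and we prove that every edge of large resistance is exposed by one of them.

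\subsection{Related work}

Landmarks and short random walks were introduced into time-space trade-offs by Broder et al.~\cite{BKRU}. Kosowski~\cite{K} combined them with Metropolis walks to reach a time-space product of $\Ot(n^2)$. From his paper we take the low node-return rate, its proof through resistances, its use in analyzing random landmarks, and the node potential $\deg(v)/d+1$, where $d$ is the average degree. Since we must not distort the resistances of the graph, we impose this potential by self-loops alone.

Optimal quantum algorithms for connectivity and minimum spanning trees are due to D\"urr et al.~\cite{DHHM}. Like~\cite{AdW}, and like the later algorithms for minimum cut~\cite{AL} and spectral approximation of matrices~\cite{AG}, they consult large tables in superposition. Logarithmic space had been achieved for problems with a short answer. Belovs and Reichardt~\cite{BR} decide $s$-$t$ connectivity in time $\Ot(n^{3/2})$ from the adjacency matrix, and Ito and Jeffery~\cite{IJ} estimate a single effective resistance. Apers et al.~\cite{AJPW} already quantize the Metropolis walk of~\cite{K}, and decide $s$-$t$ connectivity in time $\Ot(n)$ from sorted lists.

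The link between quantum walks~\cite{Sz} and electrical flows is due to Belovs~\cite{Bel}. Sampling an edge from such a flow was developed by Piddock~\cite{Pid}, Apers and Piddock~\cite{AP}, and Jeffery et al.~\cite{JKP}. Our Lemma~\ref{lem:sample} is a version of this known tool.

The reduction in Lemma~\ref{lem:reduce} also follows earlier work. It adapts the streaming algorithm of Kapralov et al.~\cite{KLMMS}, which uses the chain of regularized Laplacians of Li et al.~\cite{LMP}. That bounded independence suffices for sparsification was shown by Doron et al.~\cite{DMVZ}. Our contribution is the procedure for listing all edges of large resistance (Propositions~\ref{prop:first} and~\ref{prop:second}).

\subsection{Overview of the paper}

In Section~\ref{sec:walk} we define the walk, bound its return rate, and describe its quantum version. The latter takes time $\Ot(\sqrt t)$, and picks an edge according to the square of the current which it carries in the electrical flow associated with a walk of length $t$. In Section~\ref{sec:main} we reduce sparsification to listing all edges of resistance at least $r\approx\varepsilon^2$, and we solve the listing problem in two stages.
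\begin{itemize}
\item In Section~\ref{sec:first}, the landmarks are drawn from the stationary distribution. This takes time $\Ot(\sqrt{mn}/r)$, which is the right bound for coarse sparsifiers.
\item In Section~\ref{sec:second}, a coarse sparsifier is used to move the landmarks, classically, to nodes with a lower return rate. The time drops to $\Ot(\sqrt{mn/r})$.
\end{itemize}
Section~\ref{sec:remarks} discusses tightness, applications and limitations. The implementation is described in Appendix~A, and all deferred proofs are given in Appendices~B and~C.

\subsection{Notation and model}

The input graph $G=(V,E)$ is simple, with $m\ge n$ and with $n$ larger than a suitable constant. Its weights are integers $0\le w_e\le n^{O(1)}$. The symbols $n$, $m$, $\deg(v)$ and $d=2m/n$ are reserved for $G$, and they count edges of weight zero. The $\Ot$-notation hides factors poly-logarithmic in $n$. By w.h.p.\ we mean with probability $1-n^{-c}$, for any desired constant $c$.

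Quantum oracles return the degree of a node $v$, its $i$-th neighbor, the weight of the corresponding edge, and the position $\port_v(u)$ of a neighbor $u$ in the list of $v$. This is the quantum form of the model in~\cite{K}. For sorted lists, $\port_v(u)$ is found by binary search. An adjacency matrix is the special case in which $G$ is complete and absent edges have weight zero.

An algorithm is a classical randomized RAM which applies one- and two-qubit gates, oracle calls and measurements to a register of $O(\log n)$ qubits. Its time is the total number of operations. A \emph{filtered subgraph} is a spanning subgraph $F$ of $G$ for which membership of an edge can be computed reversibly in time $\Ot(1)$ on $O(\log n)$ qubits. Unless stated otherwise, we give its edges unit weight. Every filter we use consists of a test on the weight and at most two tests on hash values.

For a pair $e=\{u,v\}$, oriented arbitrarily, we put $b_e=\one_u-\one_v$. The effective resistance between $u$ and $v$ in a graph $X$ is denoted $R_X(e)$. By Dirichlet's principle, $1/R_X(e)$ is the minimum of $h^TL_Xh$ over all $h:V\to[0,1]$ with $h(u)=1$ and $h(v)=0$. Similarly, for a positive definite matrix $N$ and $b\neq0$,
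\begin{equation}\label{eq:var}
1/(b^TN^{-1}b)=\min\{h^TNh : b^Th=1\}.
\end{equation}
We use the following classical algorithms. They take an explicitly stored graph or matrix with $s\ge n$ non-zero entries of polynomially bounded ratio, and succeed w.h.p.
\begin{itemize}
\item A symmetric diagonally dominant system can be solved with relative error $n^{-c}$ in the norm of its matrix, for any constant $c$, in time $\Ot(s)$~\cite{ST}.
\item For a connected graph, a structure which estimates the resistance between any two nodes within a factor of $2$, in time $\Ot(1)$ per query, can be built in time $\Ot(s)$~\cite{SS}.
\item An $\varepsilon$-sparsifier with $O(n\log n/\varepsilon^2)$ edges can be found in time $\Ot(s+n/\varepsilon^2)$~\cite{SS}.
\end{itemize}

\section{Preliminaries: Short Walks and Their Electrical Flows}\label{sec:walk}

Let $\ell(v)$ be the least power of two which is at least $\deg(v)+d$. Then $\ell(v)/d$ is within a factor of two of the potential $\deg(v)/d+1$ from~\cite{K}. Writing $\ell(A)=\sum_{v\in A}\ell(v)$, we have
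$$\ell(v)\ge d\quad\text{for all } v,\qquad\qquad \mu:=\ell(V)\le 8m=4nd .$$
We pad the list of $v$ to $\ell(v)$ \emph{slots}. The walk on a filtered subgraph $F$ picks a random slot of its current node. It moves if the slot holds an edge of $F$, and stays in place otherwise. The distribution $\ell/\mu$ is stationary for every $F$, so each node has stationary probability at least $1/(4n)$, however few of its edges pass the filter.

\begin{definition}
Let $M=\mathrm{diag}(\ell)$. For a weighted graph on $V$ with Laplacian $L$, a length $t>0$, and a pair of nodes $e$, we put
$$Z_t=(L+M/t)^{-1},\qquad \varphi_{t,e}=Z_tb_e .$$
\end{definition}

For the walk on $F$, the number $\ell(y)Z_t(x,y)$ is the expected number of visits to $y$ when starting from $x$ and stopping at a geometric time of mean $t$. In electrical terms, join every node $y$ to a new \emph{ground} node by a conductance $\ell(y)/t$. Then $Z_t(x,x)$ is the resistance between $x$ and the ground. For an edge $e$ of $F$, the value $\varphi_{t,e}(x)=b_e^TZ_t\one_x$ is the current through $e$ when one unit flows from $x$ to the ground.

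The matrix $L+M/t$ is symmetric and strictly diagonally dominant, with non-positive entries off the diagonal. Hence $Z_t$ is symmetric with non-negative entries. If $Q$ is the connected component of $x$, then
\begin{equation}\label{eq:facts}
Z_t\ell=t\one,\qquad Z_t\preceq Z_{2t}\preceq 2Z_t,\qquad Z_t\preceq \frac td\, I,\qquad Z_t(x,x)\ge \frac{t}{\ell(Q)} .
\end{equation}
The first three relations follow from the definition, and the last from~\eqref{eq:var} with $h=\one_Q$.

The following lemma is our counterpart of the low node-return rate in~\cite[Lemma~2]{K}.

\begin{lemma}\label{lem:return}
Let $x$ belong to a connected component $Q$ of a filtered subgraph, with $\ell(Q)\ge t$. Then $Z_t(x,x)\le2\sqrt{t/d}$.
\end{lemma}

We now define the quantum walk from a node $x$, with parameters $t\ge1$ and $\beta>0$. It has a basis state $\ket{v,i}$ for each slot, a state $\ket{v,\bot}$ for each node, and one starting state $\ket{x,*}$. Let $\Pi_1$ be the projector onto the span of the orthonormal vectors
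$$\psi_v=\frac1{\sqrt{c_v}}\Big(\sum_{i=0}^{\ell(v)-1}\ket{v,i}+\sqrt{\tfrac{\ell(v)}{2t}}\,\ket{v,\bot}+\tfrac{[v=x]}{\sqrt{2\beta}}\,\ket{x,*}\Big),\qquad c_v=\ell(v)+\frac{\ell(v)}{2t}+\frac{[v=x]}{2\beta}.$$
Let $\Pi_2$ be the projector onto the span of $\ket{x,*}$, of all $\ket{v,\bot}$, and of the vectors
$$\ket e=\tfrac1{\sqrt2}\big(\ket{u,\port_u(v)}-\ket{v,\port_v(u)}\big),\qquad e=\{u,v\}\in E(F).$$
One step of the walk is $U=(I-2\Pi_1)(2\Pi_2-I)$. It takes $\Ot(1)$ time and $O(\log n)$ qubits (Appendix~A). Algorithm~\ref{alg} uses it to sample an edge.

\begin{algorithm}
\textbf{function} sample\_edge $(F,x,t,\beta)$ \{\\
\ind $T\gets$ least power of two which is at least $2\sqrt{3t}$; prepare $\ket{x,*}$;\\
\ind \textbf{repeat} $q=\lceil 11\log_2 n\rceil$ times \{\\
\ind\ind put a counter $k$ in uniform superposition over $0,\dots,T-1$; apply $U^k$;\\
\ind\ind apply Hadamard gates to the counter and measure it;\\
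\ind\ind \textbf{if} the outcome is not $0$ \textbf{then return} nothing;\\
\ind \}\\
\ind measure the walk; \textbf{return} the edge of $F$ in the observed slot, if any;\\
\}
\caption{The quantum version of a walk of length $t$ from $x$.}\label{alg}
\end{algorithm}

\begin{lemma}\label{lem:sample}
Algorithm~\ref{alg} runs in time $\Ot(\sqrt t)$, for $1\le t\le n^{O(1)}$. If $Z_t(x,x)\le\beta$, then it returns each edge $e$ of $F$ with probability at least
$$\frac{\varphi_{t,e}(x)^2}{4\beta}-n^{-10}.$$
\end{lemma}

As for classical walks, the probability of discovering an edge has the return rate in its denominator.

\section{An optimal algorithm for sparsification without QRAM}\label{sec:main}

Call an edge $e$ of a filtered subgraph $F$ \emph{$r$-heavy} if $R_F(e)\ge r$. To \emph{list the $r$-heavy edges} means to output a list of edges of $F$ which w.h.p.\ contains all of them. Other edges of $F$ may appear as well.

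A sparsifier is obtained by keeping each edge with probability roughly $\varepsilon^{-2}$ times its resistance. If we sample \emph{all} edges at the rate intended for $e$, then the resistance between the ends of $e$ becomes roughly $\varepsilon^2$ or more. The edges to be kept are therefore heavy in one of a few random subgraphs.

\begin{lemma}\label{lem:reduce}
Let $F$ be a filtered subgraph equipped with weights in $[1,2]$, and let $1/n\le\varepsilon<1$. An $\varepsilon$-sparsifier of $F$, with weights in $[1,2n]$, can be computed w.h.p.\ by listing the $r$-heavy edges of $O(\log^2n)$ filtered subgraphs, where $r=\Theta(\varepsilon^2/\log^2n)$. Each of their filters adds one hash test to that of $F$. The sparsifier consists of listed edges. The remaining work is classical and takes time $\Ot(n+s)$, where $s$ is the total length of the lists.
\end{lemma}

From now on we consider the listing problem, for $0<r\le1$. If $r<12/d$, then $m<6n/r$, and we can read the whole graph in time $\Ot(m)=\Ot(\sqrt{mn/r})$. So we assume $r\ge12/d$, and we use the walk lengths
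$$t_j=2^j\,dr/12,\qquad j=1,\dots,J,\qquad J=\lceil\log_2(48n)\rceil .$$
They satisfy $2\le t_j\le16m$. The next lemma shows that one of these lengths suits each heavy edge. We state it for weighted graphs, since it will also be applied to a sparsifier.

\begin{lemma}\label{lem:scale}
Let $X$ be a weighted graph on $V$, and let $e=\{u,v\}$ be a pair of nodes with $R_X(e)\ge r$. Then for some $t\in\{t_1,\dots,t_J\}$ we have, in the graph $X$,
\begin{enumerate}
\item[(i)] $Z_t(u,u)\le r$ and $Z_t(v,v)\le r$,
\item[(ii)] $\displaystyle\sum_{x\in V}\ell(x)\,\varphi_{t,e}(x)^2\ge\frac{tr}{6J}$.
\end{enumerate}
\end{lemma}

For example, an edge in the middle of a long path is exposed by short walks starting close to it. A bridge between two large expanders needs long walks, but these may start anywhere.

\subsection{An initial approach}\label{sec:first}

For each length $t=t_j$, we repeatedly draw a landmark $x$ from the distribution $\ell/\mu$, run Algorithm~\ref{alg} with $\beta=2\sqrt{t/d}$, and append the returned edge to the list.

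Fix an $r$-heavy edge $e=\{u,v\}$, let $Q$ be its component in $F$, and take $t$ from Lemma~\ref{lem:scale}. By claim~(i) and~\eqref{eq:facts}, we have $t/\ell(Q)\le Z_t(u,u)\le1$. So Lemma~\ref{lem:return} gives $Z_t(x,x)\le\beta$ for all $x\in Q$. Outside $Q$, the vector $\varphi_{t,e}$ vanishes. By Lemma~\ref{lem:sample} and claim~(ii), one trial returns $e$ with probability at least
$$\frac1{4\beta\mu}\cdot\frac{tr}{6J}-n^{-10}=\frac{r\sqrt{td}}{48J\mu}-n^{-10}.$$
The first term is $\Omega(n^{-3})$, so the second is negligible. By a union bound, all $r$-heavy edges are found w.h.p.\ if for each $t$ we perform
$$O\Big(\Big\lceil\frac{J\mu\log n}{r\sqrt{td}}\Big\rceil\Big)$$
independent trials. A trial costs $\Ot(\sqrt t)$, and so the length cancels: the time spent on each $t$ is $\Ot(m/(r\sqrt d)+\sqrt m)=\Ot(\sqrt{mn}/r)$. Since $t\ge dr/6$, there are $\Ot(n/r^{3/2})$ trials altogether.

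\begin{proposition}\label{prop:first}
For $0<r\le 1$, the $r$-heavy edges of a filtered subgraph can be listed in time $\Ot(\sqrt{mn}/r)$. The list has length $\Ot(n/r^{3/2})$.\qed
\end{proposition}

With Lemma~\ref{lem:reduce}, this gives a sparsifier in time $\Ot(\sqrt{mn}/\varepsilon^2)$. It remains to save a factor of $1/\varepsilon$.

\subsection{Removing the excess dependence on accuracy}\label{sec:second}

The loss comes from landmarks whose resistance to the ground is much larger than $r$. Much of the energy of their flows may be spent far from the edge we are looking for. We therefore let each landmark walk until it reaches a node whose resistance to the ground is $O(r)$. This walk takes place on a coarse sparsifier held in classical memory, and we only need the distribution of its endpoint.

It is convenient to list the $2r$-heavy edges of $F$, which only affects constants. Put $\delta=1/(144J)$. By Proposition~\ref{prop:first} and Lemma~\ref{lem:reduce}, we obtain a $\delta$-sparsifier $K$ of $F$ with $\Ot(n)$ edges in time $\Ot(\sqrt{mn})$. We mark quantities which refer to $K$ with a hat.

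Fix a length $t$, and let $\hat N=L_K+M/t$. By estimating resistances to the ground, we compute in time $\Ot(n)$ a set $S$ with
\begin{equation}\label{eq:S}
\{x:\hat Z_t(x,x)\le r\}\ \subseteq\ S\ \subseteq\ \{x:\hat Z_t(x,x)\le4r\}.
\end{equation}
If $S$ is empty, we skip this length. Otherwise, let $W=V\setminus S$, and define the \emph{landmark weights} on $S$ by
\begin{equation}\label{eq:nu}
\nu=\ell_S-\hat N_{SW}\hat N_{WW}^{-1}\,\ell_W ,
\end{equation}
where subscripts denote restrictions. Thus $\nu(x)$ is the part of the mass $\ell$ which first enters $S$ at $x$, before reaching the ground. These weights preserve the guarantee of Lemma~\ref{lem:scale} for the flows in $F$, even though they were computed from $K$.

\begin{lemma}\label{lem:move}
For every length $t$, we have $\nu(S)\le\mu$, and every $x\in S$ satisfies $\nu(x)\ge\ell(x)$ and $Z_t(x,x)\le5r$. Moreover, for every $2r$-heavy edge $e$ of $F$ there is a length $t\in\{t_1,\dots,t_J\}$ for which
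$$\sum_{x\in S}\nu(x)\,\varphi_{t,e}(x)^2\ge\frac{tr}{12J}.$$
\end{lemma}

The eigenvalues of $\hat N_{WW}$ lie between $d/t$ and $n^{O(1)}$. Hence one linear solve, in time $\Ot(n)$, gives every entry of $\nu$ with additive error at most $1$. Since $\nu(x)\ge\ell(x)\ge2$, sampling in proportion to the computed values picks each $x\in S$ with probability at least $\nu(x)/(3\mu)$.

We draw the landmarks in this way, and run Algorithm~\ref{alg} on $F$ with $\beta=5r$. By Lemmas~\ref{lem:sample} and~\ref{lem:move}, a trial of the appropriate length returns a given $2r$-heavy edge with probability at least
$$\frac1{3\mu}\cdot\frac1{20r}\cdot\frac{tr}{12J}-n^{-10}=\frac{t}{720J\mu}-n^{-10}.$$
So $O(\lceil J\mu\log n/t\rceil)$ trials suffice for each $t$. As $dr/6\le t\le16m$, their number is $\Ot(n/r)$, and their cost is $\Ot(m/\sqrt t)=\Ot(\sqrt{mn/r})$.

\begin{proposition}\label{prop:second}
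For $0<r\le1$, the $r$-heavy edges of a filtered subgraph can be listed in time $\Ot(\sqrt{mn/r})$. The length of the list and the classical memory used are $\Ot(n/r)$.\qed
\end{proposition}

We can now sparsify $G$. If $\varepsilon<\sqrt{n/m}$, we read and output $G$ itself. Otherwise, we divide the edges of positive weight into the $O(\log n)$ classes $2^i\le w_e<2^{i+1}$. After scaling, each class is a filtered subgraph with weights in $[1,2]$. We compute an $(\varepsilon/3)$-sparsifier of each class by Lemma~\ref{lem:reduce} and Proposition~\ref{prop:second}. Their union is an $(\varepsilon/3)$-sparsifier of $G$ with $\Ot(n/\varepsilon^2)$ edges. We sparsify it once more, classically, with accuracy $\varepsilon/3$. This takes time $\Ot(n/\varepsilon^2)$, and $n/\varepsilon^2\le\sqrt{mn}/\varepsilon$. There are $\Ot(1)$ subroutine calls which may fail, so w.h.p.\ none does. This establishes our main result.

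\begin{theorem}\label{thm:main}
For every $0<\varepsilon<1$, there is a quantum algorithm which w.h.p.\ computes an $\varepsilon$-sparsifier of $G$ with $O(n\log n/\varepsilon^2)$ edges in time $\Ot(\sqrt{mn}/\varepsilon)$. It uses $O(\log n)$ qubits, $\Ot(n/\varepsilon^2)$ bits of classical memory, and no QRAM.\qed
\end{theorem}

\section{Remarks}\label{sec:remarks}

\paragraph{Tightness of the bounds.}
A single query already occupies $\Omega(\log n)$ qubits. The optimality of the time bound is due to Apers and de Wolf~\cite{AdW}. Since our oracle also returns ports, Appendix~B gives a direct proof in our model, in which the lists are known in advance and only the weights are hidden.

\begin{proposition}\label{prop:lower}
Let $\varepsilon\le1/4$ and $a=\lfloor1/(16\varepsilon^2)\rfloor$. Let $n$ be even, and let $m=naB/2$, where $B$ is an integer exceeding an absolute constant and $aB\le n/2$. Every quantum algorithm which outputs an $\varepsilon$-sparsifier with probability at least $2/3$ needs $\Omega(\sqrt{mn}/\varepsilon)$ queries.
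\end{proposition}

\paragraph{Applications.}
Whatever is computed classically from a sparsifier now needs no QRAM. A sparsifier has the same connected components as the graph of positive-weight edges. Its minimum cut can be found in near-linear time~\cite{Karger}. If it has accuracy $\varepsilon/4$, then $\|L_H^+b-L_G^+b\|_{L_G}\le\frac\varepsilon3\|L_G^+b\|_{L_G}$ for every $b$ in the range of $L_G$. This gives the following versions of results from~\cite{DHHM,AdW}.

\begin{corollary}
With $O(\log n)$ qubits and no QRAM, one can w.h.p.\ compute a spanning forest of the positive-weight edges in time $\Ot(\sqrt{mn})$. In time $\Ot(\sqrt{mn}/\varepsilon)$, one can compute a $(1+\varepsilon)$-approximate minimum cut, or a solution of a Laplacian system with relative error $\varepsilon$ in the energy norm.\qed
\end{corollary}

\paragraph{Limits of the result.}
The input oracle is still queried in superposition, as it must be for any speedup. For a graph defined by a circuit of poly-logarithmic size, the whole computation uses $\Ot(1)$ qubits and $\Ot(\sqrt{mn}/\varepsilon)$ gates. For a graph stored in a table, the oracle is itself a read-only quantum memory.

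We do not cover unsorted lists without ports, because a step of the walk has to locate an edge in the lists of both its ends. We also leave open whether the classical memory can be made poly-logarithmic when the output is write-only.

\section*{Appendix A: Implementation}

The listing procedure of Proposition~\ref{prop:second} is summarized below. The degrees are read once and stored classically, so a landmark can be drawn in time $\Ot(1)$. Only the calls to sample\_edge use the quantum register.

\medskip\noindent
// \emph{List the $2r$-heavy edges of $F$}\\
\textbf{procedure} list\_heavy $(F,r)$ \{\\
\ind \textbf{if} $r<12/d$ \textbf{then} output all edges of $F$ and stop;\\
\ind $K\gets\frac1{144J}$-sparsifier of $F$, by Lemma~\ref{lem:reduce} and Proposition~\ref{prop:first};\\
\ind \textbf{for} $t\gets t_1,\dots,t_J$ \textbf{do} \{\\
\ind\ind compute $S$ and $\nu$ from $K$, by~\eqref{eq:S} and~\eqref{eq:nu};\\
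\ind\ind \textbf{if} $S\ne\emptyset$ \textbf{then repeat} $\Theta(\lceil J\mu\log n/t\rceil)$ times\\
\ind\ind\ind draw $x$ in proportion to $\nu$ and output sample\_edge $(F,x,t,5r)$;\\
\ind \}\\
\}

\paragraph{A step of the walk.}
The reflection $2\Pi_2-I$ fixes $\ket{x,*}$ and all $\ket{v,\bot}$. It negates every slot state, and in addition exchanges the two slots of every edge of $F$. The exchange is an involution $\sigma$ computable with $O(1)$ queries and filter evaluations. To apply it in place to a label $z$, we write $\sigma(z)$ into a spare register, swap the two registers, and erase $z=\sigma(\sigma(z))$.

For $I-2\Pi_1$, it suffices to prepare $\psi_v$ controlled on $v$. This takes $O(1)$ controlled rotations and $\log_2\ell(v)$ controlled Hadamard gates. The angles are the same for all $v\ne x$, and are computed classically. Approximating all gates to within $n^{-c}$ costs a factor of $\Ot(1)$, and has a negligible effect for a large constant $c$.

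\paragraph{Hash tests.}
We need $\kappa$-wise independent values $h(e)$, for $\kappa=O(\log n)$, uniform on the multiples of $2^{-b}$ in $[0,1)$, where $n^2<2^b\le2n^2$. Number the pairs of nodes by integers $0\le i(e)<n^2$. Let $g$ generate the multiplicative group of $\mathrm{GF}(2^b)$. It can be found w.h.p.\ in time $\Ot(n)$, by factoring $2^b-1$ with trial division. Let $h(e)$ be the value at $g^{i(e)}$ of a random polynomial of degree less than $\kappa$, read as a binary fraction.

The coefficients $a_j$ are classical and are built into the circuit. A step $y\gets g^{i(e)}y+a_j$ of Horner's rule consists of multiplications by the constants $g^{2^k}$, controlled by the bits of $i(e)$, and the addition of a constant. Each multiplication is an invertible linear map over $\mathrm{GF}(2)$, so it can be done in place with $O(b^2)$ gates. Thus a hash test takes $\Ot(1)$ time and $O(\log n)$ qubits.

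\section*{Appendix B: Auxiliary claims}

We use the matrix Bernstein inequality~\cite{Tropp}. If $X_e$ are independent symmetric $n\times n$ matrices of mean zero, with $\|X_e\|\le\alpha$ and $\|\sum_e\E X_e^2\|\le\alpha$, then
\begin{equation}\label{eq:bern}
\Pr\Big[\Big\|\sum_eX_e\Big\|\ge s\Big]\le2n\exp\Big(-\frac{s^2}{3\alpha}\Big)\qquad\text{for }0<s\le1 .
\end{equation}

\begin{lemma}\label{lem:moment}
Let $Y$ be a sum of $\kappa$-wise independent variables with values in $[0,1]$. Then $\Pr[Y>2(\E Y+\kappa)]\le2^{-\kappa}$.
\end{lemma}
\begin{proof}
Expand $Y^{i+1}$ for $i<\kappa$. In each term, the last factor either repeats one of at most $i$ earlier variables, and is bounded by $1$, or is independent of the earlier factors. Hence $\E Y^{i+1}\le(i+\E Y)\,\E Y^i$. So $\E Y^\kappa\le(\E Y+\kappa)^\kappa$, and Markov's inequality applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
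Fix an $aB$-regular bipartite graph on $n$ nodes, with sorted lists. Divide the list of each left node into $a$ blocks of $B$ edges, which gives $k=na/2$ blocks. The input $x$ chooses one edge $x_i$ in each block $i$, uniformly and independently. Chosen edges have weight $1$, and all others have weight $0$.

Let $H$ be an $\varepsilon$-sparsifier, and let $v$ be a left node. Let $A$ be the set of right ends of the chosen edges at $v$ which are missing from $H$. Let $\tau$ be the sum of the weighted degrees of the right ends of all chosen edges at $v$, so that $\E\tau\le a(a+1)\le2a^2$. Then
$$|A|=\one_v^T(L_H-L_G)\one_A\le\varepsilon\sqrt{\one_v^TL_G\one_v\cdot\one_A^TL_G\one_A}\le\varepsilon\sqrt{a\tau}.$$
The right-hand side has expectation at most $\varepsilon\sqrt{2a^3}<0.36a$. So, for random $x$ and $i$, the algorithm succeeds and outputs $x_i$ with probability at least $2/3-0.36>0.3$.

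Suppose that the algorithm makes $T$ queries. With $k$ further queries, we discard any output with more than $k$ edges or with an edge of weight zero. We defer all measurements and follow the adversary method~\cite{Amb}. Obtain $y$ from $x$ by changing $x_i$ to a random other edge of block $i$, and let $\Phi$ be the expected absolute inner product of the states on inputs $x$ and $y$. Initially $\Phi=1$. At the end $\Phi\le\sqrt{0.7}<0.85$, because $x_i$ is never output on input $y$.

Let $q_x(e)$ be the probability that the current query, on input $x$, asks for the weight of $e$. This query changes the inner product by at most
$$2\sqrt{q_x(x_i)q_y(x_i)}+2\sqrt{q_x(y_i)q_y(y_i)}.$$
We have $\E q_x(x_i)\le1/k$ and $\E q_y(x_i)\le1/(k(B-1))$, and the same holds with $x$ and $y$ exchanged. By the Cauchy--Schwarz inequality, $\Phi$ changes by at most $4/(k\sqrt{B-1})$. Thus $T+k=\Omega(k\sqrt B)$. For large $B$, this gives $T=\Omega(k\sqrt B)=\Omega(\sqrt{mn}/\varepsilon)$.
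\end{proof}

\section*{Appendix C: Proofs of technical lemmas}

\subsection*{Proof of Lemma~\ref{lem:return}}

Put $s=\sqrt{t/d}$, and choose a connected set $A\subseteq Q$ which contains $x$ and has $\min\{\lceil s\rceil,|Q|\}$ nodes. Route one unit of flow from $x$ along a spanning tree of $A$, sending the amount $\ell(y)/\ell(A)$ to the ground at each $y\in A$. Every tree edge carries at most one unit. By Thomson's principle,
$$Z_t(x,x)\le|A|-1+\sum_{y\in A}\frac{\ell(y)^2}{\ell(A)^2}\cdot\frac t{\ell(y)}\le s+\frac t{\ell(A)}.$$
If $|A|=\lceil s\rceil$, then $t/\ell(A)\le t/(ds)=s$. Otherwise $A=Q$ and $s>1$, so $t/\ell(A)\le1<s$.\qed

\subsection*{Proof of Lemma~\ref{lem:sample}}

The algorithm makes $O(qT)$ controlled steps, which gives the time bound. Let $\bar U=\frac1T\sum_{k<T}U^k$. The unnormalized state on the branch which passes all $q$ tests is $\bar U^q\ket{x,*}$. So $e$ is returned with probability at least $|\langle e|\bar U^q\ket{x,*}|^2$.

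Define a linear map $A$ from $\mathbb R^V$ to the range of $\Pi_2$ by
$$Ah=\sum_{e\in E(F)}(b_e^Th)\ket e+\sum_{v\in V}\sqrt{\ell(v)/t}\;h(v)\ket{v,\bot}+\frac{h(x)}{\sqrt\beta}\ket{x,*}.$$
Then $A^TA=Z_t^{-1}+\one_x\one_x^T/\beta$. Let $\Psi$ be the isometry with columns $\psi_v$. Directly from the definitions, $\Pi_2\Psi=A\,\mathrm{diag}(2c_v)^{-1/2}$. Since $t\ge1$,
$$\mathrm{diag}(2c_v)=(2+1/t)M+\one_x\one_x^T/\beta\preceq3t\,A^TA .$$
Hence all $n$ singular values $\sigma_k$ of $\Pi_2\Psi$ are at least $1/\sqrt{3t}$.

Take a singular value decomposition $\Pi_2\Psi y_k=\sigma_ka_k$. The vectors $a_k$ span the range of $A$, and $\Pi_1a_k=\sigma_k\Psi y_k$. The spaces $\mathrm{span}\{a_k,\Psi y_k\}$ are mutually orthogonal and invariant under both projectors. On the $k$-th space, $U$ is a rotation by the angle $2\arcsin\sigma_k$, or equals $-1$ if $\sigma_k=1$. Its eigenvalues $\lambda$ there satisfy $|1-\lambda|=2\sigma_k$. So on the sum of these spaces, $\bar U$ has norm at most $\max_k1/(T\sigma_k)\le1/2$.

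Let $z=\ket{x,*}-A(A^TA)^{-1}A^T\ket{x,*}$ be the component of the starting state orthogonal to the range of $A$. We have $\Pi_2z=z$ and $\Psi^Tz=(\Pi_2\Psi)^Tz=0$, and therefore $Uz=z$. It follows that $\|\bar U^q\ket{x,*}-z\|\le2^{-q}$. By the Sherman--Morrison formula,
$$\langle e|z\rangle=-\frac1{\sqrt\beta}\,b_e^T\big(Z_t^{-1}+\one_x\one_x^T/\beta\big)^{-1}\one_x=-\frac{\sqrt\beta}{\beta+Z_t(x,x)}\,\varphi_{t,e}(x).$$
When $Z_t(x,x)\le\beta$, the square of this number is at least $\varphi_{t,e}(x)^2/(4\beta)$. The error $2^{-q}$ lowers the probability by at most $2^{1-q}\le n^{-10}$.\qed

\subsection*{Proof of Lemma~\ref{lem:reduce}}

Let $L$ be the weighted Laplacian of $F$. Its non-zero eigenvalues lie in $[n^{-2},2n]$. Put $\eta=\varepsilon/2$ and $\gamma_k=2^{-k}\cdot2n/\eta$. We construct reweighted subgraphs $H_0,H_1,\dots$ such that
\begin{equation}\label{eq:inv}
-\eta(L+\gamma_kI)\preceq L_{H_k}-L\preceq\eta(L+\gamma_kI).
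\end{equation}
The empty graph serves as $H_0$. After $O(\log n)$ steps we have $\gamma_k\le n^{-2}$. Both Laplacians vanish on the kernel of $L$, and on its orthogonal complement $\gamma_kI\preceq L$. So $H_k$ is then an $\varepsilon$-sparsifier.

\medskip\noindent\emph{Definition of $H_{k+1}$.}
Let $N=L+\gamma_{k+1}I$ and $\rho_e=b_e^TN^{-1}b_e$. By~\eqref{eq:inv}, we have $N/2\preceq L_{H_k}+\gamma_kI\preceq3N$. Join all nodes of $H_k$ to an extra node by edges of weight $\gamma_k$, and build the resistance structure for this graph. Multiplying its answers by $6$ gives estimates with $\rho_e\le\tilde\rho_e\le24\rho_e$ for all pairs $e$.

Let $\kappa=\Theta(\log n)$ be even, and put $C=120\kappa\eta^{-2}\ln n$. Let $p_e$ be the smaller of $1$ and the least integer power of two which is at least $C\tilde\rho_e$. As $\rho_e\ge2/\|N\|\ge\eta/(2n)$, we have $p_e\ge1/n$. With these numbers fixed, draw a fresh $\kappa$-wise independent hash function $h$. The graph $H_{k+1}$ consists of the edges of $F$ with $h(e)<p_e$, with weights $w_e/p_e$.

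\medskip\noindent\emph{It satisfies~\eqref{eq:inv}.}
Put
$$Y_e=w_eN^{-1/2}b_eb_e^TN^{-1/2},\qquad X_e=\big([h(e)<p_e]/p_e-1\big)Y_e,\qquad X=\sum_{e\in E(F)}X_e .$$
We must show that $\|X\|\le\eta$. If $p_e=1$, then $X_e=0$. Otherwise $\|Y_e\|/p_e\le2/C$, so that $\|X_e\|\le2/C$ and $\E X_e^2\preceq(2/C)Y_e$. Also, $\sum_eY_e\preceq I$, and always $\|X\|\le n^2$.

If $h$ were fully independent, then~\eqref{eq:bern} would give $\Pr[\|X\|\ge\eta/2]\le2n^{1-5\kappa}$. Since $\eta/2\ge1/(4n)$, we would get
$$\E\,\mathrm{tr}X^\kappa\le n\big((\eta/2)^\kappa+2n^{1-5\kappa}n^{2\kappa}\big)\le2n(\eta/2)^\kappa .$$
The left-hand side depends only on the joint distributions of $\kappa$ hash values, so the bound holds for our $h$ too. By Markov's inequality, $\Pr[\|X\|>\eta]\le2n2^{-\kappa}$.

\medskip\noindent\emph{It can be found.}
For each power of two $p\in[1/n,1]$, let $F_p$ be the unweighted graph of those edges of $F$ for which $h(e)<p$. List the $r$-heavy edges of every $F_p$, with $r=1/(100C)$. Remove duplicates, and retain the edges with $h(e)<p_e$. It suffices to show that w.h.p.\ $R_{F_{p_e}}(e)\ge r$ for every edge $e=\{u,v\}$ of $F$.

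Let $R$ be the resistance of $e$ in the unweighted graph $F$. Then $\rho_e\le R$, and so $p_e\le48CR$. Choose $g:V\to[0,1]$ with $g(u)=1$, $g(v)=0$ and $\sum_{f\in E(F)}(b_f^Tg)^2=1/R$. The corresponding sum over $F_{p_e}$ is a sum of $\kappa$-wise independent terms in $[0,1]$, with mean $p_e/R\le48C$. By Lemma~\ref{lem:moment}, it is at most $96C+2\kappa\le100C$, except with probability $2^{-\kappa}$. Dirichlet's principle then gives $R_{F_{p_e}}(e)\ge r$. A union bound over all edges and steps completes the proof.\qed

\subsection*{Proof of Lemma~\ref{lem:scale}}

Extend the definition of $t_j$ to all $j\ge0$, and put $\rho_j=b_e^TZ_{t_j}b_e$. By~\eqref{eq:facts}, the diagonal entries of $Z_{t_j}$ are non-decreasing in $j$. They are at most $r/12$ for $j=0$, and at least $t_{J+1}/\mu\ge2r$ for $j=J+1$. So there is a largest index $k$ for which claim~(i) holds with $t=t_k$. We have $k\le J$, and claim~(i) holds for all $j\le k$. Since $Z_{2t}\preceq2Z_t$, one of the two nodes, say $u$, satisfies $Z_{t_k}(u,u)>r/2$.

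We first show that $\rho_k\ge r/3$. Let $N=L_X+M/t_k$ and $g=Z_{t_k}\one_u/Z_{t_k}(u,u)$. Then $g\ge0$, $g(u)=1$, and $g^TNg=1/Z_{t_k}(u,u)<2/r$. As $R_X(e)\ge r$, there is also a function $h:V\to[0,1]$ with $h(u)=1$, $h(v)=0$ and $h^TL_Xh\le1/r$. The pointwise minimum $f=\min\{g,h\}$ satisfies $f(u)=1$, $f(v)=0$ and $0\le f\le g$. Across any edge, the squared difference of $f$ is at most the sum of those of $g$ and $h$. Hence
$$f^TNf\le g^TNg+h^TL_Xh<3/r,$$
and~\eqref{eq:var} gives $\rho_k\ge r/3$.

On the other hand, $\rho_0\le2t_0/d=r/6$. So for some $1\le j\le k$ we have $\rho_j-\rho_{j-1}\ge r/(6J)$. Put $t=t_j$. For all $\lambda\ge0$,
$$\frac1{\lambda+1/t}-\frac1{\lambda+2/t}\le\frac1t\cdot\frac1{(\lambda+1/t)^2}.$$
Applying this to the eigenvalues of $M^{-1/2}L_XM^{-1/2}$ gives $Z_t-Z_{t/2}\preceq\frac1tZ_tMZ_t$. Therefore
$$\sum_{x\in V}\ell(x)\varphi_{t,e}(x)^2=b_e^TZ_tMZ_tb_e\ge t(\rho_j-\rho_{j-1})\ge\frac{tr}{6J},$$
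which is claim~(ii).\qed

\subsection*{Proof of Lemma~\ref{lem:move}}

Let $P$ be the $V\times S$ matrix whose rows in $S$ form the identity, and whose rows in $W$ form $-\hat N_{WW}^{-1}\hat N_{WS}$. Then $\nu=P^T\ell$. The entries of $\hat N_{WW}^{-1}$ are non-negative and those of $\hat N_{WS}$ are non-positive, so $P$ is non-negative. From $\hat N\one=\ell/t\ge0$ it follows that the row sums of $P$ are at most $1$. This proves $\nu\ge\ell$ on $S$, and $\nu(S)\le\mu$. Directly from the definition of $P$,
\begin{equation}\label{eq:harm}
g=Pg_S\qquad\text{whenever $\hat Ng$ vanishes on $W$.}
\end{equation}
Since $K$ is a $\delta$-sparsifier of $F$,
\begin{equation}\label{eq:close}
(1-\delta)\hat Z_t\preceq Z_t\preceq(1+\delta)\hat Z_t .
\end{equation}
Together with~\eqref{eq:S}, this gives $Z_t(x,x)\le5r$ on $S$.

Now let $e=\{u,v\}$ be $2r$-heavy in $F$. Then $R_K(e)\ge2r/(1+\delta)\ge r$. Take $t$ from Lemma~\ref{lem:scale} applied to $K$, and write $\hat\varphi=\hat Z_tb_e$ and $\varphi=Z_tb_e$. By claim~(i), both $u$ and $v$ belong to $S$. So~\eqref{eq:harm} applies to $\hat Z_t\one_u$, to $\hat Z_t\one_v$, and to their difference $\hat\varphi$. By the Cauchy--Schwarz inequality, $\hat\varphi(y)^2\le\sum_{x\in S}P(y,x)\hat\varphi(x)^2$ for every $y$. Summing with weights $\ell(y)$ and using claim~(ii), we get
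\begin{equation}\label{eq:two}
\sum_{x\in S}\nu(x)\hat\varphi(x)^2\ge\frac{tr}{6J}.
\end{equation}
Let $g=\hat Z_t(\one_u+\one_v)$. We have $|\hat\varphi|\le g$, so by~\eqref{eq:harm} and~\eqref{eq:facts},
\begin{equation}\label{eq:one}
\sum_{x\in S}\nu(x)|\hat\varphi(x)|\le\ell^TPg_S=\ell^Tg=2t .
\end{equation}
Finally, $b_e^T\hat Z_tb_e\le\hat Z_t(u,u)+\hat Z_t(v,v)\le2r$. Hence~\eqref{eq:close} gives, for every $x\in S$,
$$|\varphi(x)-\hat\varphi(x)|=|b_e^T(Z_t-\hat Z_t)\one_x|\le\delta\sqrt{b_e^T\hat Z_tb_e\cdot\hat Z_t(x,x)}\le3\delta r .$$
Thus $\varphi(x)^2\ge\hat\varphi(x)^2-6\delta r|\hat\varphi(x)|$ on $S$. By~\eqref{eq:two},~\eqref{eq:one} and the choice $\delta=1/(144J)$,
$$\sum_{x\in S}\nu(x)\varphi(x)^2\ge\frac{tr}{6J}-12\delta tr=\frac{tr}{12J}.$$
\qed

\end{document}
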